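# On Tukey's Median and Other Depth Estimators in Increasing Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tukey's median is the classical robust and affine equivariant estimator of multivariate location. When the dimension $p\ge2$ is fixed, its limit law is a minimax functional of a Gaussian process and has no known closed form. When $p$ grows with the sample size $n$, only the order of its error is known. This paper determines its asymptotic distribution for elliptical data whenever $p\to\infty$ and $p/n\to0$. First, we prove a Bahadur representation and show that every linear contrast is asymptotically normal, with $2/\pi$ times the variance of the corresponding univariate median. Second, for Gaussian data Tukey's median is asymptotically equivalent to the sample mean. It is therefore fully efficient, and it keeps the exact minimax constant when $o(\sqrt{np})$ observations are corrupted. Third, we obtain normal limits for the projection median, the deepest regression estimator, and a multivariate Theil–Sen estimator. The main tool is a maximal inequality for the degenerate part of the depth process.

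**Keywords:** Bahadur representation, degenerate processes, halfspace depth, maximal inequalities, superconcentration.

## 1 Introduction

### 1.1 The Set-up, the Problem, and Main Results

Given a sample of size $n$, consider an estimator of the form
$$
\hat\theta_n\in\operatorname*{argmin}_{\theta\in\mathbb R^p}L_n(\theta),\qquad L_n(\theta)=\sup_{\|u\|=1}\Gamma_n(\theta,u),\tag{1.1}
$$
where $\Gamma_n(\theta,u)$ uses signs or ranks to measure the lack of fit of $\theta$ in the direction $u$. We treat four estimators of this form:

1. Tukey's median (Tukey, 1975; Donoho and Gasko, 1992);
2. the projection median (Tyler, 1994; Zuo, 2003);
3. the deepest regression estimator (Rousseeuw and Hubert, 1999);
4. the minimizer of the largest Kendall correlation between the residuals and a linear combination of the covariates, which extends the estimator of Sen (1968).

The supremum over directions makes these estimators affine equivariant, but it also makes their distributions hard to find. For fixed $p\ge2$, the known limit laws of the first three are solutions of random minimax problems, and their efficiencies have been evaluated by simulation. For increasing $p$, the error is known to be of order $(p/n)^{1/2}$. To our knowledge, the limit law, the efficiency, and even the leading constant in the error have remained open, also for standard Gaussian data.

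We settle these questions for elliptical models under the conditions
$$
p=p_n\to\infty,\qquad p/n\to0.\tag{1.2}
$$
Theorems 2.2 and 2.3 give (i) a growth bound for $L_n$, (ii) a Bahadur representation, (iii) the exact size of the error, and (iv) asymptotic normality. Corollaries 3.1–3.4 apply them to the four estimators. With Gaussian observations or covariates, the first two have the asymptotic variance of the sample mean, the third has that of least absolute deviations regression, and the fourth has that of Wilcoxon rank regression.

### 1.2 The Location Model and Tukey's Median

For $X_1,\dots,X_n\in\mathbb R^p$, the halfspace depth of a point $x$ is
$$
D_n(x)=\inf_{\|u\|=1}\frac1n\sum_{i=1}^n\mathbf 1\{u^\top(X_i-x)\ge0\}.\tag{1.3}
$$
Tukey's median $\hat\mu_n^{\mathsf T}$ is the barycenter of the set of deepest points.

Suppose that the $X_i$ are independent $N(\mu,\Sigma)$ vectors. For $p=1$ the estimator is the sample median, whose efficiency is $2/\pi$. For $p=2$, simulations put the efficiency near three quarters (Zuo, 2003). We prove that, under (1.2),
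$$
\|\Sigma^{-1/2}(\hat\mu_n^{\mathsf T}-\bar X_n)\|=o_{\mathbb P}\big(\sqrt{p/n}\big),\qquad
\frac{\sqrt n\,\gamma^\top(\hat\mu_n^{\mathsf T}-\mu)}{(\gamma^\top\Sigma\gamma)^{1/2}}\Rightarrow N(0,1)
$$
for every sequence of nonzero vectors $\gamma$. The loss of efficiency thus disappears in high dimensions, however slowly $p$ grows. No condition is placed on the positive definite matrix $\Sigma$.

### 1.3 Related Works and the Technical Challenge

The fixed-dimensional limit of Tukey's median was derived by Nolan (1999) in the plane, and by Bai and He (1999) and Massé (2002) in general. Bai and He (1999) also treat regression depth, and Zuo (2003) treats the projection median.

In increasing dimensions, the closest result is that of Chen, Gao and Ren (2018). They show that Tukey's median attains the minimax rate $\sqrt{p/n}+\epsilon$ when a fraction $\epsilon$ of the data is contaminated. Gao (2020) and Depersin and Lecué (2023) give rates for regression depth and for projection-type medians. Minsker and Shen (2024) bound the Euclidean error of Tukey's median in terms of the effective rank of $\Sigma$. These bounds do not identify the leading constant or a limit law. Minsker and Yao (2026) approach halfspace depth through U-processes of growing order, whereas we study the ordinary depth (1.3).

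The spatial median is known to have Gaussian efficiency tending to one with $p$ (Brown, 1983). It is not affine equivariant, however, and its bias under contamination can be of order $\epsilon\sqrt p$ (Lai, Rao and Vempala, 2016).

Our approach resembles the method of Fan, Han, Li and Zhou (2020) for rank estimators in increasing dimensions. They split a discontinuous criterion into a smooth projection and a degenerate remainder. A maximal inequality with explicit dependence on the dimension then shows that the remainder does not move the optimizer. We use their bound, (F2) below, for the fourth estimator, and we split the criterion in (1.1) in a similar way. For Tukey's median the relevant decomposition is
$$
\operatorname{sgn}(u^\top Z)=\sqrt{2/\pi}\;u^\top Z+h(u^\top Z),\qquad Z\sim N(0,I_p),\tag{1.4}
$$
where $h(u^\top Z)$ is orthogonal to all linear functions of $Z$. The first term alone would produce the sample mean.

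The difficulty is that the remainder in (1.4) is not small. It carries a fraction $1-2/\pi$ of the variance in every dimension, and the supremum of the associated Gaussian process has the same order as that of the linear part. We prove instead that the supremum of the remainder increases when any appreciable linear function is added, even one chosen after seeing the data. This requires a union bound over $e^{Cp}$ directions, for which ordinary concentration inequalities are too weak.

The tools for this step come from probability. The Gaussian counterpart of the remainder is a spherical spin glass without external field. We bound the variance of its free energy by the chaos argument of Chatterjee (2009), which uses an interpolation due to Latała (see Talagrand, 2011, Section 1.4). The inequality of Paouris and Valettas (2018) converts this variance bound into a sufficiently strong lower tail bound. Uniform control of spin glasses over spherical bands appears in Subag (2024), and related deviation results appear in Huang and Sellke (2023). The passage from Gaussian to empirical processes adapts the smooth-maximum method of Chatterjee (2005) and Chernozhukov, Chetverikov and Kato (2013).

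### 1.4 Notation

Condition (1.2) is in force throughout, and $r_n=\sqrt{p/n}$. We write $\|\cdot\|$ for the Euclidean norm and $\mathbb S^{p-1}$ for the unit sphere. Unless stated otherwise, $u$ and $v$ range over $\mathbb S^{p-1}$. The empirical measure is $\mathbb P_n$, and $\operatorname{sgn}(0)=0$. The variable $N$ is standard normal, with distribution function $\Phi$. An event holds *with high probability* if its probability tends to one. The positive constants $c,C$ may change from line to line and do not depend on $n$ or $p$.

### 1.5 Paper Organization

Section 2 states the maximal inequality and the general results. Section 3 treats the four estimators. Concluding remarks close the main text, and the appendix contains the proofs.

## 2 Asymptotic Theory for the Minimax Estimator

Let $(w_i,Z_i)$, $i\le n$, be independent copies of $(w,Z)$. Here $Z\sim N(0,I_p)$, and $w\in[-1,1]$ is independent of $Z$ and has a fixed law with $\mathbb Ew^2>0$. Let $\psi:\mathbb R\to[-1,1]$ be a fixed odd nondecreasing function with $\alpha:=\mathbb E\{N\psi(N)\}>0$. In each example, the random part of the criterion is
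$$
H_n(u)=\frac1n\sum_{i=1}^nw_i\psi(u^\top Z_i).
$$
For Tukey's median, $w=1$ and $\psi=\operatorname{sgn}$. With $h(x)=\psi(x)-\alpha x$, we have
$$
H_n(u)=\frac\alpha n\sum_{i=1}^nw_iu^\top Z_i+\frac{R_n(u)}{\sqrt n},\qquad
R_n(u):=\frac1{\sqrt n}\sum_{i=1}^nw_ih(u^\top Z_i).\tag{2.1}
$$

### 2.1 A Maximal Inequality for the Degenerate Process

**Theorem 2.1.** *For every $\eta>0$ there is $\kappa>0$ such that, with high probability,*
$$
\sup_u\{R_n(u)+t^\top u\}\ge\sup_uR_n(u)+\kappa\|t\|\quad\text{for all }t\in\mathbb R^p\text{ with }\|t\|\ge\eta\sqrt p.
$$

Since $R_n$ is odd, the theorem says that the best linear approximation to $H_n$ in the supremum norm agrees, up to $o_{\mathbb P}(r_n)$, with the projection in (2.1).

To prove it, we restrict a Gaussian version of $R_n$ to the bands $\{u:u^\top v=s\}$ for a small $s>0$. Because the process is degenerate, its constant and linear components on such a band have standard deviation $O(s^2)$. The maximum of the rest has a lower tail smaller than $e^{-Kp}$ for every $K$. For a suitable $s$, it follows that each band in an exponentially large family contains a point whose value is below the global maximum by only a small multiple of $s\sqrt p$. Adding a linear function in the direction $v$ gains more than this.

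### 2.2 Main Results

We standardize the parameter in (1.1) so that its true value is $0$, and make two assumptions.

**Assumption 1.** There are numbers $\lambda_n>0$, bounded away from zero and infinity, such that for every fixed $K$,
$$
\sup_{\|\theta\|\le Kr_n}\Big|L_n(\theta)-\sup_u\{\lambda_nu^\top\theta-H_n(u)\}\Big|=o_{\mathbb P}(r_n).
$$

**Assumption 2.** There are $c>0$ and random variables $A_n=O_{\mathbb P}(r_n)$ such that, with high probability, $L_n(\theta)\ge c(\|\theta\|\wedge1)-A_n$ for all $\theta$.

Assumption 1 is a local linearization in each direction, and Assumption 2 is an identification condition. Both are verified for the four estimators under the conditions of Section 3. Define
$$
\tilde\theta_n=\frac{\alpha}{\lambda_nn}\sum_{i=1}^nw_iZ_i,\qquad\sigma_n=\frac{\alpha(\mathbb Ew^2)^{1/2}}{\lambda_n}.
$$

**Theorem 2.2.** *Under Assumptions 1 and 2, for every $\eta>0$ there is $\kappa>0$ such that, with high probability,*
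$$
L_n(\theta)-L_n(\tilde\theta_n)\ge\kappa\big(\|\theta-\tilde\theta_n\|\wedge1\big)\quad\text{whenever }\|\theta-\tilde\theta_n\|\ge\eta r_n.
$$

The next theorem allows approximate minimizers, so that it also covers corrupted samples.

**Theorem 2.3.** *Let Assumptions 1 and 2 hold, and let $0\le\epsilon_n\to0$. Suppose that, with high probability, $\hat\theta_n$ belongs to the closed convex hull of $\{\theta:L_n(\theta)\le\inf L_n+\epsilon_n\}$.*

*(i) For every $\eta>0$ there is $C_\eta$ such that $\|\hat\theta_n-\tilde\theta_n\|\le\eta r_n+C_\eta\epsilon_n$ with high probability.*

*(ii) If $\epsilon_n=o(r_n)$, then $\|\hat\theta_n-\tilde\theta_n\|=o_{\mathbb P}(r_n)$ and $\|\hat\theta_n\|=\{1+o_{\mathbb P}(1)\}\sigma_nr_n$.*

*(iii) If, in addition to the condition in (ii), the law of $\hat\theta_n-\tilde\theta_n$ is orthogonally invariant, then for every sequence of unit vectors $\gamma$,*
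$$
\sqrt n\,\gamma^\top(\hat\theta_n-\tilde\theta_n)=o_{\mathbb P}(1),\qquad\sqrt n\,\gamma^\top\hat\theta_n/\sigma_n\Rightarrow N(0,1).
$$

## 3 Asymptotic Properties of Depth Estimators

The observations in this section are independent and identically distributed, and $\Sigma$ is an unknown positive definite matrix. The vectors $\gamma\ne0$ are deterministic and may depend on $n$.

Each estimator is defined as the barycenter of the closed convex hull of the set of optimizers, with respect to Lebesgue measure on its affine span. If that set is empty or unbounded, we use the sample mean or the least squares estimator. The proofs show that this event has probability tending to zero.

### 3.1 Tukey's Median

**Assumption 3.** $X=\mu+\Sigma^{1/2}V$, where $V$ is spherically symmetric and $\mathbb P(V=0)=0$. Let $F_n$ be the distribution function of one coordinate of $V$. There are numbers $f_n>0$, bounded away from zero and infinity, such that for every positive sequence $\delta_n\to0$,
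$$
\sup_{0<x\le\delta_n}\Big|\frac{F_n(x)-1/2}{x}-f_n\Big|\to0.
$$

If $F_n$ does not depend on $n$, the last condition only asks for a positive derivative at zero. Gaussian, multivariate $t$, and multivariate Cauchy laws are therefore covered.

For studentization, let $J_n$ be the distance between the order statistics of $\gamma^\top X_1,\dots,\gamma^\top X_n$ with ranks $\lfloor n/2\rfloor\pm\lceil\sqrt n\rceil$.

**Corollary 3.1.** *Let Assumption 3 hold, and put $\sigma_n=1/(\sqrt{2\pi}f_n)$.*

*(i) We have $\|\Sigma^{-1/2}(\hat\mu_n^{\mathsf T}-\mu)\|=\{1+o_{\mathbb P}(1)\}\sigma_nr_n$ and*
$$
\Big\|\Sigma^{-1/2}(\hat\mu_n^{\mathsf T}-\mu)-\frac{\sigma_n\sqrt p}{n}\sum_{i=1}^n\frac{V_i}{\|V_i\|}\Big\|=o_{\mathbb P}(r_n).
$$

*(ii) We have*
$$
\frac{\sqrt n\,\gamma^\top(\hat\mu_n^{\mathsf T}-\mu)}{\sigma_n(\gamma^\top\Sigma\gamma)^{1/2}}\Rightarrow N(0,1),\qquad
\frac{\sqrt{8\pi}\,\gamma^\top(\hat\mu_n^{\mathsf T}-\mu)}{J_n}\Rightarrow N(0,1).
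$$

*(iii) If $V\sim N(0,I_p)$, then one may take $\sigma_n=1$, and $\|\Sigma^{-1/2}(\hat\mu_n^{\mathsf T}-\bar X_n)\|=o_{\mathbb P}(r_n)$.*

*(iv) Suppose that an adversary inspects the sample and replaces at most $\epsilon_nn$ observations, where $\epsilon_n\to0$. For every $\eta>0$ there is $C_\eta$ such that the Tukey median $\check\mu_n$ of the corrupted sample satisfies, with high probability,*
$$
\|\Sigma^{-1/2}(\check\mu_n-\mu)\|\le(1+\eta)\sigma_n\sqrt{p/n}+C_\eta\epsilon_n.
$$

The median of the numbers $\gamma^\top X_i$ has asymptotic variance $\gamma^\top\Sigma\gamma/(4nf_n^2)$. By (ii), Tukey's median reduces this by the factor $2/\pi$ for every law in Assumption 3. Part (ii) also gives confidence intervals that require no estimate of $\Sigma$.

For Gaussian data, the sample mean is minimax for bowl-shaped losses (van der Vaart, 1998, Section 8.4). The leading constant in (iv) is thus optimal, even if $\Sigma$ is known and there is no corruption.

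**Remark 3.1.** Let $T_p$ be the fixed-dimensional weak limit of $\sqrt n\,\hat\mu_n^{\mathsf T}$ under $N(0,I_p)$. Apply Corollary 3.1 along sample sizes $n_p$ that increase sufficiently fast. It follows that, as $p\to\infty$, the first coordinate of $T_p$ converges in law to $N(0,1)$, and $\|T_p\|^2/p\to1$ in probability.

### 3.2 The Projection Median

Let $\operatorname{Med}_n(u)$ and $\operatorname{MAD}_n(u)$ be the median and the median absolute deviation of $u^\top X_1,\dots,u^\top X_n$. The projection median $\hat\mu_n^{\mathsf P}$ minimizes
$$
O_n(x)=\sup_u\frac{|u^\top x-\operatorname{Med}_n(u)|}{\operatorname{MAD}_n(u)}.
$$

**Assumption 4.** There are numbers $\varrho_n>0$, bounded away from zero and infinity, such that for every $\delta>0$,
$$
\limsup_nF_n(\varrho_n-\delta)<3/4<\liminf_nF_n(\varrho_n+\delta).
$$

**Corollary 3.2.** *Under Assumptions 3 and 4, parts (i)–(iii) of Corollary 3.1 hold for $\hat\mu_n^{\mathsf P}$.*

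### 3.3 Rousseeuw and Hubert's Deepest Regression

Consider the model $Y=X^\top\beta_0+e$ without an intercept. The estimator $\hat\beta_n^{\mathsf R}$ maximizes
$$
D_n^{\mathsf R}(\beta)=\inf_u\frac1n\sum_{i=1}^n\mathbf 1\{(Y_i-X_i^\top\beta)\,u^\top X_i\ge0\}.
$$

**Assumption 5.** $X=\Sigma^{1/2}V$, where $V$ is spherically symmetric and $\mathbb P(V=0)=0$. The first coordinate of $V$ is uniformly integrable over $n$, and its absolute mean $\nu_n$ is bounded away from zero. The error $e$ is independent of $X$ and has a fixed distribution function $G$ with $G(0)=1/2$ and $0<G'(0)<\infty$.

**Corollary 3.3.** *Let Assumption 5 hold, and put $\sigma_n=1/\{\sqrt{2\pi}\,G'(0)\nu_n\}$. Then*
$$
\Big\|\Sigma^{1/2}(\hat\beta_n^{\mathsf R}-\beta_0)-\frac{\sigma_n\sqrt p}{n}\sum_{i=1}^n\operatorname{sgn}(e_i)\frac{V_i}{\|V_i\|}\Big\|=o_{\mathbb P}(r_n),
\qquad
\frac{\sqrt n\,\gamma^\top(\hat\beta_n^{\mathsf R}-\beta_0)}{\sigma_n(\gamma^\top\Sigma^{-1}\gamma)^{1/2}}\Rightarrow N(0,1).
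$$

For standard Gaussian $V$, we get $\sigma_n=1/\{2G'(0)\}$, as for least absolute deviations regression.

### 3.4 A Multivariate Theil–Sen Estimator

An unknown intercept can be removed by taking pairwise differences. In the same linear model, write $e_i(\beta)=Y_i-X_i^\top\beta$, and let $\hat\beta_n^{\mathsf S}$ minimize
$$
K_n(\beta)=\sup_u\frac1{n(n-1)}\sum_{i\ne j}\operatorname{sgn}\{e_i(\beta)-e_j(\beta)\}\operatorname{sgn}\{u^\top(X_i-X_j)\}.
$$

**Assumption 6.** $X\sim N(\mu,\Sigma)$. The error $e$ is independent of $X$ and has a fixed absolutely continuous distribution function $G$ with $I:=\int(G')^2<\infty$.

**Corollary 3.4.** *Under Assumption 6,*
$$
\Big\|\Sigma^{1/2}(\hat\beta_n^{\mathsf S}-\beta_0)-\frac1{nI}\sum_{i=1}^n\{G(e_i)-\tfrac12\}\Sigma^{-1/2}(X_i-\mu)\Big\|=o_{\mathbb P}(r_n),
$$
*and $\sqrt{12n}\,I\,\gamma^\top(\hat\beta_n^{\mathsf S}-\beta_0)/(\gamma^\top\Sigma^{-1}\gamma)^{1/2}\Rightarrow N(0,1)$.*

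These are the influence function and the variance of Wilcoxon rank regression.

## Concluding Remarks

In increasing dimensions, the minimax problem defining a depth estimator is solved, to first order, by the linear projection of the depth process. This gives normal limits and exact constants under (1.2). In particular, Tukey's median needs no modification to combine Gaussian efficiency with the optimal rate under contamination.

The results have three limitations. We give no rate for the Bahadur remainder, and the variance bound in Lemma A.3 decreases only like $1/\log p$. The proofs use spherical symmetry, so they do not cover non-elliptical laws. Finally, they do not apply when $p/n$ has a positive limit.

## A Appendix

### A.1 Additional Notation and Known Results

For a function $y$ on a sphere and $0<\delta\le1$, put
$$
\operatorname{osc}_\delta(y)=\sup_{\|u-u'\|\le\delta}|y(u)-y(u')|,\qquad\omega(\delta)=\{\delta\log(e/\delta)\}^{1/2}.
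$$
The sphere $\mathbb S^{p-1}$ has a $\delta$-net with at most $(3/\delta)^p$ points.

Call a class of functions *regular* if, for a constant $A$, it is bounded by $A$ and its $L^2(Q)$ covering numbers at radius $x\le1$ are at most $(A/x)^{Ap}$ for all probability measures $Q$. Bounded VC-subgraph classes of dimension $O(p)$ are regular. Sums, products, and integration over one argument preserve regularity (see Nolan and Pollard, 1987, Section 5). All classes below have jointly measurable Euclidean parametrizations.

Besides Gaussian concentration, Sudakov's minoration, and the Sudakov–Fernique inequality, we use the following results.

**(F1)** (Chernozhukov, Chetverikov and Kato, 2014, Corollary 5.1.) For a regular class, $\mathbb E\sup_f|\mathbb P_nf-\mathbb Ef|\le Cr_n$. If also $\sup_f\mathbb Ef^2\le\delta\le1$, then
$$
\mathbb E\sup_f|\mathbb P_nf-\mathbb Ef|\le C\{\omega(\delta)r_n+r_n^2\log(e/\delta)\}.
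$$
In particular, the supremum is $o_{\mathbb P}(r_n)$ if $\sup_f\mathbb Ef^2\to0$.

**(F2)** (Nolan and Pollard, 1987, Theorem 6; Fan et al., 2020, Lemma A.3.) For a bounded VC-subgraph class of kernels of dimension $O(p)$, the degenerate second-order term in the Hoeffding decomposition is uniformly $O_{\mathbb P}(p/n)$.

**(F3)** (Dudley's entropy bound.) Let $W$ be a centered Gaussian process on $\mathbb S^{m-1}$, $m\le p$, with
$$
\mathbb E\{W(u)-W(u')\}^2\le2\|u-u'\|.\tag{A.1}
$$
Then $\mathbb E\operatorname{osc}_\delta(W)\le C\omega(\delta)\sqrt p$. If also $\sup_u\mathbb EW(u)^2\le\delta$, then $\mathbb E\sup W\le C\omega(\delta)\sqrt p$.

**(F4)** (Paouris and Valettas, 2018.) Let $g$ be a standard Gaussian vector, and let $\Lambda$ be convex with $0<\operatorname{Var}\Lambda(g)<\infty$. For an absolute constant $c>0$ and all $x>1$,
$$
\mathbb P\big\{\Lambda(g)\le\mathbb E\Lambda(g)-x\sqrt{\operatorname{Var}\Lambda(g)}\big\}\le e^{-cx^2}.
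$$

### A.2 Proofs in Section 2

#### A.2.1 Auxiliary Lemmas

**Lemma A.1.** *There are constants $a_j\ge0$, nonzero only for odd $j\ge3$, such that $0<\sum_ja_j\le1$ and, with $q=u^\top u'$,*
$$
\mathbb ER_n(u)R_n(u')=\sum_ja_jq^j,\qquad
2\sum_ja_j(1-q^j)\le\mathbb E\{\psi(u^\top Z)-\psi(u'^\top Z)\}^2\le2\|u-u'\|.
$$

*Proof.* Expand $h$ in orthonormal Hermite polynomials, and let $a_j$ be $\mathbb Ew^2$ times the square of the $j$th coefficient. The function $h$ is odd and orthogonal to $x$. It is nonzero because $\psi$ is bounded. Orthogonality gives every claim except the last inequality.

For that inequality, write
$$
|\psi(x)-\psi(x')|^2\le2\int_{-1}^1\big|\mathbf 1\{\psi(x)>y\}-\mathbf 1\{\psi(x')>y\}\big|\,dy.
$$
Each set $\{\psi>y\}$ is empty, the whole line, or a half-line. The probability that exactly one of $u^\top Z$ and $u'^\top Z$ lies in a half-line with endpoint $b$ is
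$$
\int_q^1\frac{e^{-b^2/(1+\rho)}}{\pi\sqrt{1-\rho^2}}\,d\rho\le\frac{\arccos q}{\pi}\le\frac{\|u-u'\|}2.
$$
Taking expectations completes the proof. ∎

Let $g_j$ be independent standard Gaussian vectors in $(\mathbb R^p)^{\otimes j}$, and define
$$
R(u)=\sum_{j\le p}\sqrt{a_j}\,\langle g_j,u^{\otimes j}\rangle,\qquad\xi(q)=\sum_{j\le p}a_jq^j.
$$
The process $R$ has covariance $\xi(u^\top u')$. It satisfies (A.1), and its law is orthogonally invariant. Put
$$
M=\mathbb E\sup_uR(u),\qquad M(s)=\mathbb E\sup\{R(u):u_1=s\}.
$$
Parametrize the band $\{u:u_1=s\}$ by $u=(s,\sqrt{1-s^2}\,x)$ with $x\in\mathbb S^{p-2}$. On this band, the covariance of $R$ is
$$
\xi\{s^2+(1-s^2)x^\top x'\}.\tag{A.2}
$$

**Lemma A.2.** *There is $c_0\in(0,1)$ with the following property. For each $a\in(0,1/4]$ and all sufficiently large $p$, some $s\in[c_0a,\sqrt a]$ satisfies $M(s)\ge M-\sqrt a\,s\sqrt p$.*

*Proof.* *Step 1.* We show that an independent linear term raises the expected maximum. The sphere contains $e^{cp}$ points with pairwise inner products at most $1/2$. Since some $a_j$ is positive, Sudakov's minoration gives $M\ge2c_1\sqrt p$ for a constant $c_1>0$ and large $p$.

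Write $R=R'+R''$, where $R'$ contains the terms with $j\le k$. By (F3), we can fix $k$, independently of $p$, so that $\mathbb E\sup R''\le c_1\sqrt p$. If $u^*$ maximizes $R$, then $\mathbb ER'(u^*)\ge c_1\sqrt p$.

Let $g\sim N(0,I_p)$ be independent of $R$. The inequality $1-q^j\le j(1-q)$ gives $\mathbb E\{R'(u)-R'(u')\}^2\le k\|u-u'\|^2$. Applying Sudakov–Fernique and then evaluating at $u^*$, we get
$$
\mathbb E\sup_u\{R(u)+ag^\top u\}
\ge\mathbb E\sup_u\big\{\sqrt{1+a^2/k}\,R'(u)+R''(u)\big\}
\ge M+\frac{c_1a^2}{3k}\sqrt p.
$$
By orthogonal invariance and $\mathbb E(\|g\|-\sqrt p)^2\le2$, the left side is at most $\mathbb E\sup_u\{R(u)+a\sqrt p\,u_1\}+1$.

*Step 2.* We select a band. Every point of the sphere is within $\pi/p$ of one of the bands with $s_j=\cos(j\pi/p)$, $0\le j\le p$. The maximum of $R$ on each band is sub-Gaussian about its mean, with variance parameter at most one. Together with (F3), this gives
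$$
\mathbb E\sup_u\{R(u)+a\sqrt p\,u_1\}\le\max_j\{M(s_j)+as_j\sqrt p\}+C\sqrt{\log p}.
$$
Hence, for a constant $c_0\in(0,1)$ and large $p$, some $s'\in[-1,1]$ satisfies
$$
M(s')+as'\sqrt p\ge M+c_0a^2\sqrt p.
$$
Since $M(s')\le M$, we have $s'\ge c_0a$. Also, $M(s')\ge M-as'\sqrt p$.

The function $\xi$ is increasing on $[-1,1]$. By (A.2) and Sudakov–Fernique, $M(s)$ is therefore nonincreasing on $[0,1]$. Take $s=s'\wedge\sqrt a$. Then $M(s)\ge M(s')$ and $as'\le\sqrt a\,s$, which proves the claim. ∎

The next lemma is the spherical version of the argument of Chatterjee (2009).

**Lemma A.3.** *Let $m>4$ and $B\ge1$. Let $W(x)=\langle g,\varphi(x)\rangle$ for $x\in\mathbb S^{m-1}$, where $g$ is a finite-dimensional standard Gaussian vector and $\varphi$ is continuous. Suppose that $\langle\varphi(x),\varphi(x')\rangle=\zeta(x^\top x')$ with $|\zeta(q)|\le q^2$. Put*
$$
\Lambda(g)=\frac1b\log\int e^{bW(x)}\,dx,\qquad b=B\sqrt m,
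$$
*where $dx$ is the uniform probability measure. Then*
$$
\operatorname{Var}\Lambda(g)\le\frac{\log(32B^2)}{\log(m/4)}+\frac4m.
$$

*Proof.* Let $g,g'$ be jointly Gaussian standard vectors with cross-covariance $\tau I$. Given $(g,g')$, draw $x_1,x_2$ from the density proportional to $e^{b\langle g,\varphi(x)\rangle}$, and draw $x_1',x_2'$ from the corresponding density for $g'$. The four draws are conditionally independent. Write $\mathbb E_\tau$ for the overall expectation and $q_{ij}=x_i^\top x_j'$. The four variables $q_{ij}$ have the same law.

For a smooth function $F$ with derivatives of polynomial growth, Gaussian integration by parts gives
$$
\frac d{d\tau}\mathbb E_\tau F(g,g')=\sum_l\mathbb E_\tau\,\partial_{g_l}\partial_{g_l'}F(g,g').\tag{A.3}
$$
Since $\nabla\Lambda(g)$ is the conditional mean of $\varphi(x_1)$, it follows that
$$
\operatorname{Var}\Lambda(g)=\int_0^1\Upsilon(\tau)\,d\tau,\qquad
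\Upsilon(\tau):=\mathbb E_\tau\langle\nabla\Lambda(g),\nabla\Lambda(g')\rangle=\mathbb E_\tau\zeta(q_{11}).
$$
By the Hermite expansion of $\nabla\Lambda$, the function $\Upsilon$ is a power series with nonnegative coefficients. Moreover, $\Upsilon(1)\le1$.

We next bound $\Upsilon$ at a small correlation. For $y\ge0$, put $\Theta(\tau,y)=\mathbb E_\tau\exp(ymq_{11}^2)$. By (A.3),
$$
\partial_\tau\Theta=b^2\,\mathbb E_\tau\Big[e^{ymq_{11}^2}\{\zeta(q_{11})-\zeta(q_{12})-\zeta(q_{21})+\zeta(q_{22})\}\Big].
$$
Hölder's inequality gives $\mathbb E_\tau q_{ij}^2q_{11}^{2l}\le\mathbb E_\tau q_{11}^{2l+2}$ for every integer $l\ge0$. Expanding the exponential and using $|\zeta(q)|\le q^2$, we obtain $\partial_\tau\Theta\le4B^2\partial_y\Theta$. Thus $\Theta(\tau,1/4-4B^2\tau)$ is nonincreasing on $[0,\tau_0]$, where $\tau_0=1/(32B^2)$.

At $\tau=0$, the points $x_1$ and $x_1'$ are independent. They are uniform on the sphere because the law of $W$ is orthogonally invariant. The even moments of $\sqrt m\,q_{11}$ are then at most those of $N$. Therefore
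$$
1+\frac m8\,\mathbb E_{\tau_0}q_{11}^2\le\Theta(\tau_0,1/8)\le\Theta(0,1/4)\le\sqrt2,
$$
and so $\Upsilon(\tau_0)\le4/m$.

Put $T=\log(1/\tau_0)$. Hölder's inequality for the power series gives $\Upsilon(e^{-t})\le(4/m)^{t/T}$ for $0\le t\le T$. Monotonicity gives $\Upsilon\le4/m$ on $[0,\tau_0]$. Integrating these two bounds proves the lemma. ∎

**Lemma A.4.** *Let $W$ be a centered Gaussian process on $\mathbb S^{p-2}$ satisfying (A.1). Suppose that its covariance is $\zeta(x^\top x')$, where $\zeta$ is a polynomial with nonnegative coefficients, $\zeta(0)=\zeta'(0)=0$, and $\zeta(1)\le1$. For all $\varepsilon,K>0$ there is $p_0$, depending only on $\varepsilon$ and $K$, such that*
$$
\mathbb P\{\sup W\le\mathbb E\sup W-\varepsilon\sqrt p\}\le e^{-Kp}\qquad(p\ge p_0).
$$

*Proof.* Represent $W$ by Gaussian tensors, as we did for $R$. Then Lemma A.3 applies with $m=p-1$. A ball of radius $\delta$ on the sphere has measure at least $(\delta/3)^m$, so
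$$
\sup W-\operatorname{osc}_\delta(W)-\frac{\sqrt m\log(3/\delta)}B\le\Lambda(g)\le\sup W.
$$
Using (F3), choose $\delta$ and then $B$, depending only on $\varepsilon$, so that $\mathbb E\Lambda\ge\mathbb E\sup W-\varepsilon\sqrt p/2$. The function $\Lambda$ is convex, and $\operatorname{Var}\Lambda\le C_\varepsilon/\log p$ by Lemma A.3. For large $p$, (F4) now bounds the probability in question by $\exp(-c_\varepsilon p\log p)$. ∎

For fixed $\eta>0$ and a bounded function $y$ on $\mathbb S^{p-1}$, define
$$
\Psi(y)=\inf_v\sup_u\{y(u)+\eta v^\top u\}-\sup_uy(u).
$$

**Lemma A.5.** *There is $\kappa_0>0$, depending on $\eta$, such that $\mathbb P\{\Psi(R/\sqrt p)\ge\kappa_0\}\to1$.*

*Proof.* Fix $a\in(0,1/4]$ so small that
$$
3\sqrt a+8s\sqrt{\log(6/s)}\le\eta/4\qquad\text{for all }0<s\le\sqrt a.\tag{A.4}
$$
Take $s$ from Lemma A.2. Put $\ell=\log(6/s)$ and $\varepsilon=c_0a^{3/2}$, so that $\varepsilon\le\sqrt a\,s$. Let $\mathcal V$ be an $(s/2)$-net of $\mathbb S^{p-1}$ with at most $e^{\ell p}$ points.

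Expand (A.2) as
$$
\xi\{s^2+(1-s^2)q\}=\xi_0+\xi_1q+\zeta(q),
$$
where $\zeta$ contains the powers of order at least two. All coefficients are nonnegative, and $\zeta(1)\le1$. Since $\xi$ has no terms of order below three and $s\le1/2$, we have $\xi_0\le s^6$ and $\xi_1\le3s^4$.

For each fixed $v$, the restriction of $R$ to $\{u:u^\top v=s\}$ thus has the law of
$$
\sqrt{\xi_0}\,g_0+\sqrt{\xi_1}\,g^\top x+W(x),\qquad x\in\mathbb S^{p-2}.
$$
Here $(g_0,g)\sim N(0,I_p)$, and $W$ is an independent Gaussian process with covariance $\zeta$. Its increments have variance at most that of the increments of the sum, so Lemma A.4 applies to $W$.

The sum of the first two terms is bounded in absolute value by $2s^2\|(g_0,g)\|$. In particular, $\mathbb E\sup W\ge M(s)-2s^2\sqrt p$. Gaussian concentration gives
$$
\mathbb P\{\|(g_0,g)\|>3\sqrt{\ell p}\}\le e^{-2\ell p}.
$$
Apply Lemma A.4 with $K=2\log\{6/(c_0a)\}\ge2\ell$, and take a union bound over $\mathcal V$. For large $p$, with probability at least $1-2e^{-\ell p}$, every $v\in\mathcal V$ satisfies
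$$
\sup_{u:\,u^\top v=s}R(u)\ge M(s)-\varepsilon\sqrt p-8s^2\sqrt{\ell p}\ge M-(2\sqrt a+8s\sqrt\ell)\,s\sqrt p.
$$
Also, $\sup R\le M+\varepsilon\sqrt p$ with high probability. By (A.4), each of these bands then contains a point where $R\ge\sup R-\eta s\sqrt p/4$.

Given any unit vector $v$, choose $v'\in\mathcal V$ within $s/2$ of it, and take such a point $u$ on the band of $v'$. Then $v^\top u\ge s/2$. Hence $\Psi(R/\sqrt p)\ge\eta s/4\ge\eta c_0a/4$. ∎

#### A.2.2 Proof of Theorem 2.1

We transfer Lemma A.5 to $R_n$ in four steps. Put $\kappa_1=\kappa_0/7$.

*Step 1: discretization.* Fix $0<\delta\le\min\{1/2,\kappa_1/(4\eta)\}$ and a $\delta$-net $\mathcal U$ with at most $(3/\delta)^p$ points. Define $\Psi_\delta$ like $\Psi$, with $u$ and $v$ restricted to $\mathcal U$. Then
$$
|\Psi(y)-\Psi_\delta(y)|\le2\operatorname{osc}_\delta(y)+2\eta\delta.
$$
The class $\{w\psi(u^\top z)\}$ is regular because $\psi$ is bounded and monotone. Apply (F1) and Lemma A.1 to its increments. The linear part of $R_n/\sqrt p$ has expected oscillation at most $\delta$. Hence
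$$
\mathbb E\operatorname{osc}_\delta(R_n/\sqrt p)\le C\omega(\delta)+o(1).
$$
By (F3), the same bound holds for $R/\sqrt p$. For either process $y$, Markov's inequality gives
$$
\mathbb P\{|\Psi(y)-\Psi_\delta(y)|>\kappa_1\}\le C\omega(\delta)/\kappa_1+o(1),\tag{A.5}
$$
where $C$ does not depend on $\delta$.

*Step 2: truncation.* Let $T=r_n^{-1/6}$, $d(x)=\operatorname{sgn}(x)(|x|-T)_+$, and $h_T=h+\alpha d$. The function $h_T$ is odd and is bounded by $2T$ for large $n$.

We have $v_n:=\mathbb E\{d(N)^2e^{|d(N)|}\}\to0$. For $|z|\le1$,
$$
\mathbb E\exp\{zw\,d(u^\top Z)\}\le\exp(z^2v_n/2).
$$
Put $\rho_n=\sqrt{v_n}\vee r_n$ and $z=r_n/\rho_n$. The exponential moment bound gives
$$
\mathbb E\max_{u\in\mathcal U}\Big|\sum_iw_i\,d(u^\top Z_i)\Big|
\le\frac{\log(2|\mathcal U|)+nz^2v_n/2}{z}\le C_\delta\,\rho_n\sqrt{np}.
$$
Define independent centered vectors $\Xi_i=\{w_ih_T(u^\top Z_i)/\sqrt{np}\}_{u\in\mathcal U}$, and let $S=\sum_i\Xi_i$. We have shown that
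$$
\max_{u\in\mathcal U}|S_u-R_n(u)/\sqrt p|=o_{\mathbb P}(1).\tag{A.6}
$$
Let $S'=\{R(u)/\sqrt p\}_{u\in\mathcal U}$ be independent of $S$. Since $\mathbb E\{h_T(N)-h(N)\}^2\to0$ and $\sum_{j>p}a_j\to0$, the entries of $\operatorname{Cov}S-\operatorname{Cov}S'$ are uniformly $o(1/p)$.

*Step 3: interpolation.* In $\Psi_\delta$, replace each maximum of numbers $x_l$ by $b^{-1}\log\sum_le^{bx_l}$, and replace the minimum by $-b^{-1}\log\sum_le^{-bx_l}$. Call the resulting function $\tilde\Psi$. Taking $b=Bp$ with a sufficiently large constant $B$, we have
$$
|\tilde\Psi-\Psi_\delta|\le3\log(3/\delta)/B\le\kappa_1.
$$

Let $\|D^jF\|_1$ denote the supremum, over the argument, of the sum of the absolute values of all $j$th partial derivatives of $F$. Direct differentiation shows that a smoothed maximum or minimum has $\|D^j\cdot\|_1\le Cb^{j-1}$ for $j=1,2,3$.

Choose a smooth function $\chi$ with $\mathbf 1\{x\ge5\kappa_1\}\le\chi(x)\le\mathbf 1\{x\ge4\kappa_1\}$, and put $F=\chi\circ\tilde\Psi$. The chain rule gives
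$$
\|D^2F\|_1\le Cp,\qquad\|D^3F\|_1\le Cp^2,
$$
with constants depending on $\delta$ and $\kappa_1$.

Let $S_\tau=\sqrt\tau S+\sqrt{1-\tau}S'$. Gaussian integration by parts gives
$$
2\frac d{d\tau}\mathbb EF(S_\tau)=\tau^{-1/2}\sum_i\mathbb E\langle\nabla F(S_\tau),\Xi_i\rangle-\mathbb E\langle D^2F(S_\tau),\operatorname{Cov}S'\rangle.
$$
Expand $\nabla F$ about $S_\tau-\sqrt\tau\,\Xi_i$, which is independent of $\Xi_i$. The constant term contributes zero. In the linear term, average over $\Xi_i$ and then move the argument of $D^2F$ back to $S_\tau$. Every coordinate of $\Xi_i$ is bounded by $2T/\sqrt{np}$, so
$$
\Big|\tau^{-1/2}\mathbb E\langle\nabla F(S_\tau),\Xi_i\rangle-\mathbb E\langle D^2F(S_\tau),\operatorname{Cov}\Xi_i\rangle\Big|\le\frac{C\|D^3F\|_1T^3}{(np)^{3/2}}.
$$
Summing over $i$ and integrating over $\tau$ yields
$$
|\mathbb EF(S)-\mathbb EF(S')|\le Cp\cdot o(1/p)+CT^3r_n\to0.\tag{A.7}
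$$

*Step 4: conclusion.* Lemma A.5 and (A.5) give $\mathbb EF(S')\ge1-C\omega(\delta)/\kappa_1-o(1)$. By (A.7), the same lower bound holds for $\mathbb P\{\Psi_\delta(S)\ge3\kappa_1\}$. The function $\Psi_\delta$ is $2$-Lipschitz in the maximum norm. Hence (A.6) and (A.5) give
$$
\liminf_n\mathbb P\{\Psi(R_n/\sqrt p)\ge\kappa_1\}\ge1-C\omega(\delta)/\kappa_1,
$$
where $C$ comes from (A.5) and does not depend on $\delta$. Letting $\delta\to0$ shows that the probability tends to one.

On this event, the convex function $t\mapsto\sup_u\{R_n(u)+t^\top u\}-\sup_uR_n(u)$ vanishes at zero and is at least $\kappa_1\sqrt p$ when $\|t\|=\eta\sqrt p$. By convexity, it is at least $(\kappa_1/\eta)\|t\|$ whenever $\|t\|\ge\eta\sqrt p$. ∎

#### A.2.3 Proof of Theorem 2.2

Let $L_n^0(\theta)=\sup_u\{\lambda_nu^\top\theta-H_n(u)\}$. Replacing $u$ by $-u$ and using (2.1), we get
$$
L_n^0(\theta)=n^{-1/2}\sup_u\big\{R_n(u)+\sqrt n\lambda_n(\tilde\theta_n-\theta)^\top u\big\}.
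$$
Theorem 2.1 therefore gives $\kappa'>0$ such that, with high probability,
$$
L_n^0(\theta)-L_n^0(\tilde\theta_n)\ge\kappa'\|\theta-\tilde\theta_n\|\quad\text{whenever }\|\theta-\tilde\theta_n\|\ge\eta r_n.\tag{A.8}
$$

Both $\|\tilde\theta_n\|$ and $\sup|H_n|$ are $O_{\mathbb P}(r_n)$, the latter by (F1). Assumption 1 then gives $L_n(\tilde\theta_n)=O_{\mathbb P}(r_n)$. Given $\varepsilon>0$, choose $K$ so that, for large $n$ and with probability at least $1-\varepsilon$,
$$
\|\tilde\theta_n\|\le Kr_n,\qquad L_n(\tilde\theta_n)+A_n\le cKr_n/2.
$$

For $\|\theta\|\le Kr_n$, Assumption 1 transfers (A.8) to $L_n$, with $\kappa'/2$ in place of $\kappa'$. For $\|\theta\|>Kr_n$ and $Kr_n\le1$, Assumption 2 gives
$$
L_n(\theta)-L_n(\tilde\theta_n)\ge\frac c2(\|\theta\|\wedge1)\ge\frac c4(\|\theta-\tilde\theta_n\|\wedge1).
$$
The constant $\kappa=(\kappa'/2)\wedge(c/4)$ does not depend on $\varepsilon$, so the theorem follows. ∎

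#### A.2.4 Proof of Theorem 2.3

For large $n$ we have $\epsilon_n<\kappa$. By Theorem 2.2, with high probability all $\epsilon_n$-minimizers lie in the closed ball with center $\tilde\theta_n$ and radius $\eta r_n+\epsilon_n/\kappa$. So does their closed convex hull. This proves (i).

Conditionally on the $w_i$, the vector $\sqrt n\,\tilde\theta_n/\sigma_n$ is centered Gaussian with covariance $(\mathbb P_nw^2/\mathbb Ew^2)I_p$. Hence
$$
\|\tilde\theta_n\|=\{1+o_{\mathbb P}(1)\}\sigma_nr_n,\qquad\sqrt n\,\gamma^\top\tilde\theta_n/\sigma_n\Rightarrow N(0,1).\tag{A.9}
$$
Since $\eta$ is arbitrary, (ii) follows from (i).

For (iii), put $\Delta_n=\hat\theta_n-\tilde\theta_n$. Orthogonal invariance gives
$$
\mathbb E\big\{n(\gamma^\top\Delta_n)^2\,\big|\,\|\Delta_n\|\big\}=\|\Delta_n\|^2/r_n^2=o_{\mathbb P}(1).
$$
The conditional Markov inequality and (A.9) complete the proof. ∎

### A.3 Proofs in Section 3

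#### A.3.1 A Common Reduction

By equivariance we may take $\Sigma=I_p$, $\mu=0$, and $\beta_0=0$. In every example, an orthogonal transformation of the observations or covariates preserves the law of the sample and transforms both $\hat\theta_n$ and $\tilde\theta_n$ in the same way. The invariance condition in Theorem 2.3(iii) therefore holds.

The criteria in Sections 3.1, 3.3, and 3.4 take finitely many values, so their optima are attained. Once Assumptions 1 and 2 are verified, Theorem 2.2 shows that the set of optimizers is bounded with high probability.

Given independent uniform vectors $U_i\in\mathbb S^{p-1}$, we obtain standard Gaussian vectors by putting $Z_i=\chi_iU_i$. Here the $\chi_i$ are independent chi variables with $p$ degrees of freedom, independent of the $U_i$. The summands $Z_i-\sqrt p\,U_i$ are centered, so
$$
\mathbb E\Big\|\frac1n\sum_i(Z_i-\sqrt p\,U_i)\Big\|^2\le\frac2n=o(r_n^2).\tag{A.10}
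$$

**Lemma A.6.** *Suppose that $L_n(\theta)=\sup_u\mathbb P_nk_{\theta,u}+o_{\mathbb P}(r_n)$ uniformly in $\theta$, where $\{k_{\theta,u}\}$ is regular. Let $\lambda_n>0$ be bounded away from zero and infinity. Assume the following, with (a) and (b) holding uniformly over $u$ and $\|\theta\|\le Kr_n$ for each fixed $K$:*

*(a) $\mathbb Ek_{\theta,u}=\lambda_nu^\top\theta+o(r_n)$;*

*(b) $\mathbb E\{k_{\theta,u}+w\psi(u^\top Z)\}^2\to0$;*

*(c) $\sup_u\mathbb Ek_{\theta,u}\ge c(\|\theta\|\wedge1)$ for all $\theta$ and all large $n$.*

*Then Assumptions 1 and 2 hold. Moreover, uniformly over $u$ and $\|\theta\|\le Kr_n$,*
$$
\mathbb P_nk_{\theta,u}=\lambda_nu^\top\theta-H_n(u)+o_{\mathbb P}(r_n).\tag{A.11}
$$

*Proof.* Apply the local bound in (F1) to the functions in (b), and use (a). This gives (A.11) and Assumption 1. The global bound in (F1), together with (c), gives Assumption 2. ∎

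#### A.3.2 Proof of Corollary 3.1

Take $L_n=1-2D_n$, $w=1$, $\psi=\operatorname{sgn}$, and $U_i=V_i/\|V_i\|$. Lemma A.6 is applied to
$$
k_{\theta,u}=1-2\cdot\mathbf 1\{u^\top V\ge u^\top\theta\}.
$$
For $p\ge2$, spherical symmetry implies that $F_n$ is continuous. Thus
$$
\mathbb Ek_{\theta,u}=2F_n(u^\top\theta)-1,\qquad
\mathbb E\{k_{\theta,u}+\operatorname{sgn}(u^\top V)\}^2=4|F_n(u^\top\theta)-\tfrac12|.
$$
Assumption 3 gives (a) and (b), with $\lambda_n=2f_n$.

There is $\delta_0>0$ such that $F_n(x)-1/2\ge f_nx/2$ for $0<x\le\delta_0$ and large $n$. Otherwise Assumption 3 would fail along some sequence tending to zero. By monotonicity and symmetry,
$$
|F_n(x)-\tfrac12|\ge c(|x|\wedge1).\tag{A.12}
$$
Taking $u=\theta/\|\theta\|$ proves (c).

Since $\alpha=\sqrt{2/\pi}$, we have $\tilde\theta_n=\sigma_nn^{-1}\sum_iZ_i$. Theorem 2.3 and (A.10) give (i) and the first limit in (ii). For Gaussian data we may take $Z_i=V_i$ and $f_n=(2\pi)^{-1/2}$, which gives (iii).

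For the studentized limit, normalize $\|\gamma\|=1$, and let $Q_-\le Q_+$ be the order statistics defining $J_n$. The variables $F_n(Q_\pm)$ are uniform order statistics. Both are $1/2+O_{\mathbb P}(n^{-1/2})$, and their difference is $2n^{-1/2}\{1+o_{\mathbb P}(1)\}$. By (A.12), $Q_\pm=O_{\mathbb P}(n^{-1/2})$. Assumption 3 now gives
$$
J_n=\frac{2+o_{\mathbb P}(1)}{f_n\sqrt n}=\{1+o_{\mathbb P}(1)\}\frac{\sqrt{8\pi}\,\sigma_n}{\sqrt n},
$$
which completes the proof of (ii).

For (iv), corruption changes $L_n$ by at most $2\epsilon_n$ at every point. Every deepest point of the corrupted sample is therefore a $4\epsilon_n$-minimizer of the original $L_n$. Apply Theorem 2.3(i) and (A.9). ∎

#### A.3.3 Proof of Corollary 3.2

Keep the notation of the preceding proof. Taking $\theta=xu$ in (A.11) gives, uniformly over $u$ and $|x|\le Kr_n$,
$$
2\mathbb P_n\mathbf 1\{u^\top V<x\}-1=\lambda_nx-H_n(u)+o_{\mathbb P}(r_n).
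$$
Fix $\varepsilon>0$ and evaluate at $x=H_n(u)/\lambda_n\pm\varepsilon r_n$. This is permitted because $\sup|H_n|=O_{\mathbb P}(r_n)$. With high probability, the left side is positive at the upper point and negative at the lower point, for every $u$. The median lies between the two points. Hence
$$
\sup_u|\lambda_n\operatorname{Med}_n(u)-H_n(u)|=o_{\mathbb P}(r_n).
$$

By (F1), the empirical distribution functions of all projections are uniformly within $o_{\mathbb P}(1)$ of $F_n$. Since $\sup_u|\operatorname{Med}_n(u)|=o_{\mathbb P}(1)$, Assumption 4 yields
$$
\sup_u|\operatorname{MAD}_n(u)-\varrho_n|=o_{\mathbb P}(1).
$$

Put $L_n=\lambda_n\varrho_nO_n$. The last two displays and the oddness of $H_n$ give Assumption 1. They also give, with high probability,
$$
L_n(\theta)\ge\frac{\lambda_n}2\Big\{\|\theta\|-\sup_u|\operatorname{Med}_n(u)|\Big\},
$$
which implies Assumption 2. On the same event $L_n$ is finite, convex, and coercive, so its minimum is attained. The conclusions follow from Theorem 2.3 as before. ∎

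#### A.3.4 Proof of Corollary 3.3

Take $L_n=1-2D_n^{\mathsf R}$, $w=1$, $\psi=\operatorname{sgn}$, and $U_i=\operatorname{sgn}(e_i)V_i/\|V_i\|$. The $U_i$ are uniform because $\mathbb P(e=0)=0$. Put
$$
k_{\theta,u}=1-2\cdot\mathbf 1\{(e-\theta^\top V)\,u^\top V\ge0\}.
$$
Then $\mathbb Ek_{\theta,u}=\mathbb E[\{2G(\theta^\top V)-1\}\operatorname{sgn}(u^\top V)]$.

Write $2G(x)-1=2G'(0)x+x\rho(x)$, where $\rho$ is bounded and tends to zero at the origin. Spherical symmetry gives $\mathbb E\{V\operatorname{sgn}(u^\top V)\}=\nu_nu$. By uniform integrability, the term involving $\rho$ contributes $o(\|\theta\|)$ as $\|\theta\|\to0$, uniformly in $n$ and $u$. This proves (a), with $\lambda_n=2G'(0)\nu_n$.

The second moment in (b) is at most $4\mathbb P(|e|\le|\theta^\top V|)\le C\|\theta\|$.

For (c), take $u=\theta/\|\theta\|$. Since $|2G(x)-1|\ge c(|x|\wedge1)$, we have
$$
\mathbb Ek_{\theta,u}\ge c\,\mathbb E\{(\|\theta\|\,|u^\top V|)\wedge1\}.
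$$
Uniform integrability and the lower bound on $\nu_n$ imply $\mathbb P(|u^\top V|\ge c')\ge c'$ for some $c'>0$. This proves (c). Lemma A.6, Theorem 2.3, and (A.10) complete the proof. ∎

#### A.3.5 Proof of Corollary 3.4

Take $Z=X$ and $L_n=K_n/2$. After replacing $u$ by $-u$, the kernel of the U-process is
$$
m_{\theta,u}=-\operatorname{sgn}\{e-e'-\theta^\top(Z-Z')\}\operatorname{sgn}\{u^\top(Z-Z')\}.
$$
These kernels form a bounded VC-subgraph class of dimension $O(p)$. By Hoeffding's decomposition and (F2), uniformly in $\theta$,
$$
L_n(\theta)=\sup_u\mathbb P_nk_{\theta,u}+O_{\mathbb P}(r_n^2),\qquad
k_{\theta,u}=\mathbb E(m_{\theta,u}\mid e,Z)-\tfrac12\mathbb Em_{\theta,u}.
$$
The class $\{k_{\theta,u}\}$ is regular. Moreover, $k_{0,u}=-w\psi(u^\top Z)$ with
$$
w=2G(e)-1,\qquad\psi=2\Phi-1,\qquad\mathbb Ew^2=\tfrac13,\qquad\alpha=\pi^{-1/2}.
$$

The variable $e-e'$ has a symmetric continuous density whose value at zero is $I$. A coordinate of $Z-Z'$ has absolute mean $2/\sqrt\pi$. Apply the calculations of Section A.3.4 to $(e-e',Z-Z')$. Since $\mathbb Ek_{\theta,u}=\mathbb Em_{\theta,u}/2$, they give (a) and (c), with $\lambda_n=2I/\sqrt\pi$. They also give $\mathbb E(m_{\theta,u}-m_{0,u})^2\le C\|\theta\|$, and (b) follows by Jensen's inequality.

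Thus $\tilde\theta_n=(2nI)^{-1}\sum_iw_iZ_i$ and $\sigma_n^2=1/(12I^2)$. Lemma A.6 and Theorem 2.3 give the result. ∎
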